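\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newcommand\les{\lesssim}
\newcommand\R{\mathbb{R}}
\newcommand\bD{\mathbf{D}}
\newcommand\cL{\mathcal{L}}
\newcommand\cN{\mathcal{N}}
\newcommand\cW{\mathcal{W}}
\newcommand\cE{\mathcal{E}}
\newcommand\cM{\mathcal{M}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Energy dispersed Schr\"odinger maps in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A theorem of Sterbenz and Tataru says that a wave map of large energy stays regular as long as its energy is dispersed. We prove the corresponding result for energy critical Schr\"odinger maps, with no symmetry assumption: a solution with small mean oscillation on a time interval has its gradient bounded in $L^4_{t,x}$ in terms of the energy alone, and it extends beyond that interval. For maps into the hyperbolic plane this holds at every energy. For maps into the sphere it holds below the mass of the ground state of the cubic NLS, and this threshold cannot be raised. As applications, we show that singularities in this energy range generate nonconstant bubbles, and we obtain a class of global solutions of arbitrarily large energy.
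\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This article addresses a basic question in the large data theory of Schr\"odinger maps: can a solution become singular while its oscillation remains small at every scale?

Let $\cM$ be the sphere $\mathbb S^2$ or the hyperbolic plane $\mathbb H^2$, with curvature $\kappa=1$, respectively $\kappa=-1$, and complex structure $J$. The Schr\"odinger map equation and its conserved energy are
\begin{equation}\label{SM}
\partial_t u=J(u)\sum_{j=1}^2\nabla_j\partial_j u,\quad u:I\times\R^2\to\cM,
\qquad E(u)=\frac12\int_{\R^2}|\nabla u|^2dx .
\end{equation}
Both are invariant under the scaling $u\mapsto u(\lambda^2t,\lambda x)$. We realize $\cM$ in $\R^3$ as the unit sphere or the upper sheet of the hyperboloid, and let $o=(0,0,1)$. A solution is \emph{classical} if $u-o\in C(I;H^k)$ for all $k$. Data in this class generate a unique maximal classical solution, which can be continued as long as its Sobolev norms stay bounded; see \cite{SSB,DW,McG}.

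Let us review what is known at the critical regularity. Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT1} proved that solutions of small energy are global, and Li \cite{Li} treated compact K\"ahler targets. Smith \cite{Sm1,Sm2} allowed larger energy, provided that each dyadic frequency shell carries little of it; see also Dodson \cite{Do3} and Dodson and Marzuola \cite{DM}. Dodson and Smith \cite{DS} reduced the large data problem to the control of a spacetime norm of $L^4$ type for $\nabla u$, and related criteria were recently given by Chung and Han \cite{CH1}. In the equivariant class there are large data scattering results \cite{BIKT2,BIKT3}, as well as blow-up solutions into $\mathbb S^2$ with energy slightly above $4\pi$ \cite{MRR,Pe}. Without symmetry the large data problem is open for both targets.

For wave maps, Sterbenz and Tataru solved the large data problem in two steps. In \cite{ST1} they proved that a solution of any energy obeys spacetime bounds, and is regular, on every interval where $\sup_\lambda\|P_\lambda u\|_{L^\infty}$ is small. This is the \emph{energy dispersion} condition. Its failure produces a nonconstant bubble, which in \cite{ST2} is shown to lead to a harmonic map. To our knowledge the first step has had no counterpart for \eqref{SM}.

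There is a genuine difference between the two equations. A wave packet with a very high carrier frequency has small amplitude, but under \eqref{SM} its self-interaction remains of size one. Let $Q$ be the positive radial $H^1(\R^2)$ solution of $\Delta Q-Q+Q^3=0$, and let
\[
E_Q=\|Q\|_{L^2}^2<4\pi .
\]
Wei \cite{Wei} and Chung and Han \cite{CH2} constructed classical travelling waves into $\mathbb S^2$ which converge uniformly to $o$ while their energies converge to $E_Q$. These solutions are as dispersed as one wishes, and their $L^4_{t,x}$ norm is infinite. Our main result says that below this energy, and at all energies for $\mathbb H^2$, the energy dispersion theorem is true.

We measure dispersion intrinsically. For $u:\R^2\to\cM$ and $0<r\le\infty$ let
\[
\osc_r(u)=\sup_B\frac1{|B|^2}\int_B\int_B\dist(u(x),u(y))\,dx\,dy,
\]
where $B$ runs over the discs of radius at most $r$.

\begin{theorem}\label{main}
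Let $E>0$. If $\cM=\mathbb S^2$, assume $E<E_Q$. There exist $\epsilon=\epsilon(E)>0$ and $C(E)<\infty$ with the following property. If $u$ is a classical solution of \eqref{SM} on an interval $I$, with $E(u)\le E$ and
\begin{equation}\label{disp}
\sup_{t\in I}\osc_r(u(t))\le\epsilon,\qquad r=\epsilon^{-1}|I|^{\frac12},
\end{equation}
then
\begin{equation}\label{L4}
\|\nabla u\|_{L^4(I\times\R^2)}\le C(E).
\end{equation}
Moreover $u$ extends as a classical solution past each finite endpoint of $I$.
\end{theorem}

The travelling waves above show that for the sphere \eqref{L4} fails for every $E>E_Q$. For this target the hypothesis of \cite{ST1} implies \eqref{disp}. Indeed, on a disc of radius $\varrho$ we can split $u$ at the frequencies $\varrho^{-1}$ and $L\varrho^{-1}$ to obtain
\[
\osc_\infty(u)\les L\sup_\lambda\|P_\lambda u\|_{L^\infty}+L^{-1}E(u)^{\frac12},\qquad L\ge1 .
\]
The word ``dispersed'' has a stronger meaning in \cite{Sm1,Sm2}, where it refers to the smallness of $\sup_\lambda\|P_\lambda\nabla u\|_{L^2}$. That condition is imposed on the data, while \eqref{disp} is imposed on the solution. On the other hand, \eqref{disp} allows all of the energy to sit in a single dyadic shell.

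We give two applications. The first is the input needed for a bubbling analysis.

\begin{corollary}\label{bubble}
Let $u$ be a classical solution with $\kappa E(u)<E_Q$ which blows up at a finite time $T$. Then there exist $t_n\uparrow T$, $x_n\in\R^2$, $r_n\to0$ and isometries $g_n$ of $\cM$ such that $g_nu(t_n,x_n+r_n\,\cdot)$ converges in $L^1_{loc}$ to a nonconstant map of finite energy. In particular, $u(t)$ cannot have a modulus of continuity which is uniform as $t\uparrow T$.
\end{corollary}

The second involves only the initial data. For a nonconstant map into $\mathbb H^2$, written in geodesic polar coordinates $(\rho,\vartheta)$ about $o$, consider the magnetization and the momentum
\[
\mathsf N(u)=\int(\cosh\rho-1)\,dx,\qquad \mathsf P(u)=\int(\cosh\rho-1)\nabla\vartheta\,dx .
\]
They satisfy $|\mathsf P|^2\le\mathsf N\,E(u)$.

\begin{corollary}\label{mono}
Let $\cM=\mathbb H^2$. For every $E>0$ there is $\epsilon'(E)>0$ such that any classical initial datum with
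\[
E(u_0)\le E,\qquad E(u_0)-\frac{|\mathsf P(u_0)|^2}{\mathsf N(u_0)}\le\epsilon'(E)
\]
generates a global solution, which satisfies \eqref{L4} with $I=\R$.
\end{corollary}

Such data exist at every energy. For instance, take $u_0=\exp_o(\tau f(x)e^{ix_1/\tau})$ with $f$ a real Schwartz function and $\tau$ small; then $E(u_0)\to\frac12\|f\|_{L^2}^2$ as $\tau\to0$, while the deficit is $O(\tau^2)$.

Theorem \ref{main} is the analogue of \cite{ST1} only. We do not exclude the bubbles in Corollary \ref{bubble}, so the large data conjecture remains open. For the sphere we do not decide the case $E=E_Q$, nor whether dispersion alone prevents blow-up above $E_Q$. Our constants are not explicit.

\subsection{The main ideas}
We argue by contradiction, with solutions whose $L^4$ norm equals a large number $K$ and whose oscillation tends to zero. The aim is to show that each small frequency block of $\nabla u$ approximately solves the cubic NLS, with errors that can be controlled \emph{independently of $K$}. Dodson's theorems \cite{Do1,Do2} then bound $K$. A similar reduction of wave packets to the cubic NLS appears in the work of Killip, Stovall and Visan \cite{KSV} on the Klein--Gordon equation.

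The main obstacle is the low frequency magnetic potential, which is not small even for dispersed solutions. We first subtract from the connection an explicit quadratic form, which accounts for the curvature created by the high frequencies. This correction is what generates the cubic NLS. The rest of the connection is placed in an axial gauge transverse to the direction of propagation, where it is dominated by the line integrals of the low frequency energy density.

That density moves slowly compared to the wave, so it can serve as a weight in a local smoothing estimate. This is a variant of the bilinear virial identities of Planchon and Vega \cite{PV}, of the density-flux method of Ifrim and Tataru \cite{IT}, and of the div-curl lemma of Wang and Zhou \cite{WZ}. Estimates of this family were applied to \eqref{SM} in \cite{Sm1,Do3,DM}. In our setting the total effect of the low frequencies turns out to be bounded by the energy, and hence it is small on a bounded number of subintervals.

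Finally, we need transversal interactions to vanish in the limit. For this we pass Tao's bilinear restriction estimate \cite{Tao}, with an exponent below $2$, to solutions which are not free waves, and we interpolate it with the dispersion hypothesis. The use of exponents below $2$ to obtain information on such waves goes back to \cite{ST1} and to Candy and Herr \cite{CaHe}. Bejenaru \cite{Be} interpolates an estimate of this kind with a supremum bound in order to transfer the bilinear $L^2$ estimate.

\subsection{Notation}
The letters $\lambda,\mu,\nu$ denote powers of $2$. The operator $P_{\le\mu}$ has a smooth radial symbol which equals $1$ for $|\xi|\le\mu$ and $0$ for $|\xi|\ge2\mu$. We set
\[
P_\lambda=P_{\le\lambda}-P_{\le\lambda/2},\qquad f_{\le\mu}=P_{\le\mu}f,\qquad f_{>\mu}=P_{>\mu}f=f-f_{\le\mu}.
\]
We write $p(D)$ for the spatial multiplier with symbol $p$, and $f^h(t,x)=f(t,x+h)$. The spectrum of a function is the support of its spatial Fourier transform. We let $\|\cdot\|_p$ be the norm in $L^p(I\times\R^2)$, we abbreviate $L^q_tL^r_x$ to $L^qL^r$, and we put $S=L^\infty L^2\cap L^4_{t,x}$. Greek indices run over $0,1,2$, with $\partial_0=\partial_t$; Latin indices run over $1,2$ and are summed when repeated.

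From Section \ref{sgauge} on, $M\ge1$ is a bound for $\|\nabla u\|_{L^\infty L^2}$ and $K$ is a bound for $\|\nabla u\|_4$. \emph{Implicit constants may depend on $M$, but not on $K$.} Constants which also depend on $K$ are denoted by $C_K$ and are nondecreasing in $K$.

\section{The gauged equation}\label{sgauge}

In this section we write the equation in the Coulomb gauge and localize it in frequency. Let $u$ be a classical solution on $I=[t_0,t_1]$. Given a unit section $e$ of $u^*T\cM$, define
\[
\psi_\alpha=\langle\partial_\alpha u,e\rangle+i\langle\partial_\alpha u,Je\rangle,\qquad
A_\alpha=\langle\nabla_\alpha e,Je\rangle,\qquad \bD_\alpha=\partial_\alpha+iA_\alpha .
\]
As usual (see \cite{BIKT1,DS}),
\begin{equation}\label{struct}
\bD_\alpha\psi_\beta=\bD_\beta\psi_\alpha,\qquad \psi_0=i\bD_j\psi_j,\qquad
F_{\alpha\beta}:=\partial_\alpha A_\beta-\partial_\beta A_\alpha=\kappa\im(\psi_\alpha\bar\psi_\beta).
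\end{equation}
We write $\psi=(\psi_1,\psi_2)$ and $A=(A_1,A_2)$, so that $|\psi|=|\nabla u|$. From \eqref{struct},
\[
F_{0j}=\kappa\,\partial_kT_{jk},\qquad T_{jk}=\re(\bar\psi_j\psi_k)-\tfrac12\delta_{jk}|\psi|^2 .
\]
Since $dF=0$, the potentials
\begin{equation}\label{coul}
A_j=\Delta^{-1}\partial_kF_{kj},\qquad A_0=-\kappa\Delta^{-1}\partial_j\partial_kT_{jk}
\end{equation}
have curvature $F$. Thus we can rotate $e$ so that \eqref{coul} holds. Then $\dv A=0$, we have $\psi\in C^1(I;H^k)$ for all $k$, and
\begin{equation}\label{eq}
(\partial_t-i\Delta+2A\cdot\nabla)\psi=-N,\qquad N=iA_0\psi+N',\qquad N'_j=i|A|^2\psi_j+F_{jk}\psi_k .
\end{equation}

Let $b=\|F_{12}\|_2^{1/2}\le K$. We have $|A|\les|x|^{-1}*|F_{12}|$, so the Hardy--Littlewood--Sobolev, Plancherel and Bernstein inequalities give
\begin{equation}\label{Ab}
\|A\|_4\les b,\quad \|\nabla A\|_2\les b^2,\quad \|A_0\|_2\les K^2,\quad
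\|N'\|_{4/3}\les b^2K,\quad \|A_{\le\mu}\|_\infty\les\mu .
\end{equation}

The linear operator that we work with is
\[
\cL_\mu=\partial_t-i\Delta+2A_{\le\mu}\cdot\nabla+iA_{0,\le\mu}.
\]
Its potentials are real and $\dv A=0$, hence
\begin{equation}\label{mass}
\partial_t|w|^2+2\dv\big(\im(\bar w\nabla w)+A_{\le\mu}|w|^2\big)=2\re(\bar w\,\cL_\mu w).
\end{equation}

\begin{lemma}\label{Lloc}
i) Let $p\in C_c^\infty(\R^2)$, $P=p(D)$ and $\mathcal C=P(A_0\psi)-A_{0,\le\mu}P\psi$. Then
\[
\|\cL_\mu P\psi+i\mathcal C\|_{4/3}\les_{p,\mu}b^2K,\qquad \|\cL_\mu P\psi\|_{4/3}\les_{p,\mu}K^3 .
\]
Moreover $\|\cL_\mu\psi_{\le\mu}\|_{4/3}\les K^3$ uniformly in $\mu$.

ii) Let $p$ be supported in $\frac12\le|\xi|\le2$, let $c\le\frac1{32}$ be dyadic, and let $f_\lambda=\cL_{c\lambda}\,p(D/\lambda)\psi$. Then
\[
\sum_\lambda\|f_\lambda\|_{4/3}^2\les_{p,c}K^6+K^4\sum_\lambda\|P_\lambda\psi\|_4^2,\qquad
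\|f_\lambda\|_{4/3}\les_{p,c}K^2\|\psi_{>c\lambda/4}\|_4 .
\]
\end{lemma}

\begin{proof}
From \eqref{eq},
\[
\cL_\mu P\psi=-2[P\partial_j,A_{j,\le\mu}]\psi-2P\partial_j(A_{j,>\mu}\psi)-PN'-i\mathcal C .
\]
The commutator is bounded in $L^{4/3}$ by $\|\nabla A\|_2\|\psi\|_4$, and $\|A_{>\mu}\|_2\les\mu^{-1}\|\nabla A\|_2$. Together with \eqref{Ab} and scaling, this proves i).

In ii) we have $\mu=c\lambda$ and $P=p(D/\lambda)$. The commutator and $A_{0,\le\mu}P\psi$ involve only frequencies of $\psi$ between $\lambda/4$ and $4\lambda$. The first bound then follows from
\[
\sum_\lambda\lambda^2\|A_{>c\lambda}\|_2^2\les_c\|\nabla A\|_2^2,\qquad
\sum_\lambda\|p(D/\lambda)N\|_{4/3}^2\les_p\|N\|_{4/3}^2,
\]
where the last inequality is a consequence of the Littlewood--Paley and Minkowski inequalities. For the second bound, note that $A_{>\mu}$ and $PN$ are multilinear in $\psi$, and that they vanish if every factor is replaced by $\psi_{\le\mu/4}$. So one factor can be taken to be $\psi_{>\mu/4}$, and we estimate it in $L^4$.
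\end{proof}

\section{Local smoothing estimates and a change of phase}\label{slin}

In this section we develop the linear theory for $\cL_\mu$. We then use it to derive dyadic and bilinear bounds for $\psi$, with constants depending on $K$. No dispersion is assumed.

Let $\delta>0$ be a small absolute constant, to be fixed in Lemma \ref{Lsm}. A \emph{$\lambda$-cell} is a disc
\[
\Omega=\{|\xi-\xi_0|\le\delta\lambda\},\qquad \lambda/2\le|\xi_0|\le2\lambda,
\]
and $s\Omega$ denotes its concentric dilate by the factor $s$. When working with a given cell we rotate the coordinates so that $\xi_0=(|\xi_0|,0)$.

\subsection{A moving weight}
Let $Rf(x_1)=\int f(x_1,x_2)\,dx_2$ and $k_\mu(s)=\mu(1+\mu^2s^2)^{-1}$. We define
\[
m(t,x_1)=k_\mu*R|\psi_{\le\mu}|^2,\qquad \sigma_\mu=K\|\cL_\mu\psi_{\le\mu}\|_{4/3}\les K^4 .
\]
Since $\psi_{\le\mu}=P_{\le2\mu}\psi_{\le\mu}$ and $k_\mu*k_\mu\les k_\mu$, we have
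\begin{equation}\label{mdom}
R|\psi_{\le\mu}|^2+\mu^{-2}R|\nabla\psi_{\le\mu}|^2+k_\mu*m\les m .
\end{equation}
Also $m(t,x_1+s)\le2(1+\mu^2s^2)m(t,x_1)$. Suppose that $w$ has spectrum in $\Omega$ and $\mu\le\delta\lambda$. Then $(\nabla-i\xi_0)w$ is $\delta\lambda$ times the convolution of $w$ with a normalized Schwartz kernel at scale $(\delta\lambda)^{-1}$. Therefore, at each time and for each $h\in\R^2$,
\begin{equation}\label{gard}
\|(m^h)^{\frac12}(\nabla-i\xi_0)w\|_{L^2_x}\le C\delta\lambda\|(m^h)^{\frac12}w\|_{L^2_x},
\end{equation}
where $C$ is an absolute constant.

\begin{lemma}\label{Lsm}
There is $c_0=c_0(M)>0$ such that, if $\mu\le c_0\lambda$ and $w$ has spectrum in $\Omega$, then
\begin{equation}\label{smooth}
\sup_h\lambda\|(m^h)^{\frac12}w\|_2^2\les(1+\sigma_\mu)\|w\|_{L^\infty L^2}^2+\|\cL_\mu w\|_{4/3}\|w\|_4 .
\end{equation}
If $w$ is a free Schr\"odinger wave, the last term may be omitted.
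\end{lemma}

\begin{proof}
Let $\Phi(t,x_1)=\int_{-\infty}^{x_1}m$, so that $0\le\Phi\les1$. We apply \eqref{mass} to $\psi_{\le\mu}$ and integrate in $x_2$. By \eqref{Ab} and \eqref{mdom},
\[
|\partial_t\Phi|\les\mu m+s(t),\qquad \int_Is(t)\,dt\le\sigma_\mu .
\]
Applying \eqref{mass} to $w$ gives
\[
\frac d{dt}\int\Phi^h|w|^2=2\int m^h\big(\im(\bar w\partial_1w)+A_{1,\le\mu}|w|^2\big)
+\int\partial_t\Phi^h|w|^2+2\int\Phi^h\re(\bar w\cL_\mu w).
\]
We fix $\delta$ so small that \eqref{gard} implies $\int m^h\im(\bar w\partial_1w)\ge\frac\lambda4\int m^h|w|^2$. The terms of size $\mu\int m^h|w|^2$ are absorbed if $c_0$ is small, and integration in time gives \eqref{smooth}. For a free wave we use the same identity without the potentials.
\end{proof}

From now on $\mu\le c_0\lambda$. For an interval $I'\subset I$ we define, with all norms taken on $I'\times\R^2$,
\[
\|g\|_{\cN(I')}=\inf\big\{\|g_1\|_{L^{4/3}}+\|g_2\|_{L^1L^2}+\lambda^{-\frac12}\|g_3\|_{L^2}:\ g=g_1+g_2+m^{\frac12}g_3\big\}.
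\]
Let $\tilde P$ be a multiplier whose symbol takes values in $[0,1]$ and is supported in $\Omega$, and let $t'$ be the left endpoint of $I'$. Then
\begin{equation}\label{duh}
\Big\|\int_{t'}^te^{i(t-s)\Delta}\tilde Pg(s)\,ds\Big\|_{L^4(I'\times\R^2)}\les(1+\sigma_\mu)^{\frac12}\|g\|_{\cN(I')} .
\end{equation}
Indeed, for the integral over all of $I'$ this follows from the $L^4$ Strichartz estimate and the dual of Lemma \ref{Lsm} for free waves. The Christ--Kiselev lemma \cite{CK} allows us to truncate the integral, because the time exponents in $\cN$ are smaller than $4$.

\subsection{Removing the magnetic potential}
We introduce
\[
\phi=\Delta^{-1}\dv\psi_{>\mu},\qquad G=\Delta^{-1}\dv N_{>\mu},\qquad
\gamma_\mu=\mu\|\phi\|_4+\mu\|G\|_{4/3}.
\]
We have $\gamma_\mu\les K+K^3$. Expanding $\phi$ and $G$ in dyadic pieces also gives
\begin{equation}\label{gamma}
\sum_\mu\gamma_\mu^2\les K^6+\sum_\lambda\|P_\lambda\psi\|_4^2 .
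\end{equation}
With $\psi^+=\psi+\psi_{\le\mu}$, define the real quadratic potentials
\begin{equation}\label{W}
W_j=-\frac\kappa2P_{\le\mu}\im(\bar\phi\,\psi^+_j),\qquad W_0=-\frac\kappa2P_{\le\mu}\re(\bar\phi\,\dv\psi^+),
\end{equation}
and the operator $\cW=2W_j\partial_j+\partial_jW_j+iW_0$, in which $\partial_jW_j$ acts by multiplication. Writing $\bar\phi\dv\psi^+=\dv(\bar\phi\psi^+)-\nabla\bar\phi\cdot\psi^+$, we see that for $w$ with spectrum in $\Omega$,
\begin{equation}\label{Wb}
\|\cW w\|_{4/3}\les\lambda\mu^{-1}K^2\|w\|_4 .
\end{equation}

\begin{proposition}\label{Pphase}
There is a real function $\theta$ with $\|\nabla\theta\|_\infty\les\mu$ such that, for every $w$ with spectrum in $\Omega$,
\begin{equation}\label{conj}
e^{-i\theta}(\partial_t-i\Delta)(e^{i\theta}w)=\cL_\mu w-\cW w+\cE w,
\end{equation}
where for every interval $I'\subset I$,
\begin{equation}\label{Eb}
\|\cE w\|_{\cN(I')}\les\lambda^{\frac12}\|m^{\frac12}w\|_{L^2(I'\times\R^2)}+C_K(\lambda\mu^{-1}b+\gamma_\mu)\|w\|_S .
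\end{equation}
\end{proposition}

\begin{proof}
Write $\gamma=\gamma_\mu$. The Sobolev and Gagliardo--Nirenberg inequalities give
\begin{gather*}
\mu\|\phi\|_{L^\infty L^2}+\mu^{\frac12}\|\phi\|_{L^\infty\dot H^{1/2}}+\|\nabla\phi\|_{L^\infty L^2}\les1,\\
\|\nabla\phi\|_4+\mu\|\phi\|_8^2\les K,\qquad \|G\|_{L^{4/3}L^4}\les K^3 .
\end{gather*}

\textbf{Step 1: correcting the connection.} Let
\[
\chi_\alpha=\psi_\alpha-\bD_\alpha\phi,\qquad
a_\alpha=-\frac\kappa2\im\big(\bar\phi(\psi_\alpha+\chi_\alpha)\big),\qquad
\tilde A_\alpha=P_{\le\mu}(A_\alpha-a_\alpha).
\]
By \eqref{struct}, $\bD_\alpha\chi_\beta-\bD_\beta\chi_\alpha=-iF_{\alpha\beta}\phi$. Using also $\bD_\alpha\phi=\psi_\alpha-\chi_\alpha$, we find
\[
\partial_\alpha a_\beta-\partial_\beta a_\alpha=F_{\alpha\beta}+\kappa\im(\bar\chi_\alpha\chi_\beta)+\frac\kappa2|\phi|^2F_{\alpha\beta}.
\]
Hence the curvature of $\tilde A$ is
\begin{equation}\label{Ft}
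\tilde F_{\alpha\beta}=-\kappa P_{\le\mu}\Big(\im(\bar\chi_\alpha\chi_\beta)+\frac12|\phi|^2F_{\alpha\beta}\Big).
\end{equation}

The point is that $\chi$ contains no linear high frequency part. By \eqref{struct} we have $|\curl\psi|\les|A||\psi|$. Therefore
\begin{equation}\label{chij}
\chi_j=\psi_{j,\le\mu}+\rho_j,\qquad
\rho_j=\Delta^{-1}\partial_kP_{>\mu}(\partial_k\psi_j-\partial_j\psi_k)-iA_j\phi,\qquad \mu\|\rho_j\|_2\les bK .
\end{equation}
Next, $\psi_0=i\dv\psi-A\cdot\psi$, and we compute $\partial_t\phi$ from \eqref{eq}. This gives
\begin{equation}\label{chi0}
\chi_0=i\dv\psi_{\le\mu}+\rho_0+G-iA_0\phi,
\end{equation}
where $\rho_0=2\Delta^{-1}\partial_j\partial_kP_{>\mu}(A_j\psi_k)-A\cdot\psi$ satisfies $\|\rho_0\|_2\les bK$.

We also need two bounds for the spatial components of $a$. We have
\[
|a_j|\les|\phi|(|\psi|+|\nabla\phi|)+|A||\phi|^2 .
\]
Kato's inequality $\int|x-y|^{-1}|\phi(x)|^2dx\les\|\phi\|_{\dot H^{1/2}}^2$ and the pointwise bound on $A$ yield $\mu\|a_j\|_{L^\infty L^1}\les1$. H\"older's inequality and $\dot H^{1/2}\subset L^4$ yield $\mu\|a_j\|_{L^4L^{4/3}}\les\gamma+b$. By Bernstein's inequality,
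\begin{equation}\label{At}
\|\tilde A_j\|_\infty\les\mu,\qquad \|\tilde A_j\|_4\les b+\gamma,\qquad \|\tilde F_{12}\|_{L^\infty L^1}\les1 .
\end{equation}

\textbf{Step 2: the axial gauge.} Define
\[
A'_2=0,\qquad A'_\alpha=\int_{-\infty}^{x_2}\tilde F_{2\alpha}\,dx_2',\quad \alpha=0,1 .
\]
At each time the components of $\tilde F$ are integrable and have compact spectrum, so they vanish at infinity. Since $d\tilde F=0$, the form $A'$ has curvature $\tilde F$. Hence $\tilde A-A'=d\theta$ for some real $\theta$. By \eqref{At} and Bernstein's inequality in $x_1$, we have $|A_1'|\les\mu$, and so $|\nabla\theta|\les\mu$.

Let $\mathcal K_\mu$ be the kernel of $P_{\le\mu}$. For any $f$,
\begin{equation}\label{Rb}
R\big(|\mathcal K_\mu*f|+\mu^{-1}|\partial_1\mathcal K_\mu*f|\big)\les k_\mu*R|f|\le\mu\|f\|_{L^1_x}.
\end{equation}
We apply this to \eqref{Ft}. By \eqref{chij}, the expression defining $\tilde F_{12}$ is bounded by $|\psi_{\le\mu}|^2$ plus $|\rho_1|^2+|\rho_2|^2+|\phi|^2|F_{12}|$, up to a constant. The latter sum has $L^1_{t,x}$ norm $O(\mu^{-2}b^2K^2)$. Thus
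\begin{equation}\label{A1}
\mu|A_1'|+|\partial_1A_1'|\les\mu m+V_1(t),\qquad \|V_1\|_{L^1_t}\les b^2K^2 .
\end{equation}

For $\tilde F_{02}$, we use \eqref{chij} and \eqref{chi0} to write
\begin{align*}
|\chi_0||\chi_2|\les{}&\mu|\psi_{\le\mu}|^2+\mu^{-1}|\nabla\psi_{\le\mu}|^2+\mu|\rho_2|^2+\mu^{-1}|\rho_0|^2\\
&+(|G|+|A_0\phi|)(|\psi|+|\nabla\phi|+|A\phi|).
\end{align*}
By \eqref{mdom} and \eqref{Rb}, the first two terms contribute $O(\mu m)$ to $A_0'$. The next two have $L^1_{t,x}$ norm $O(\mu^{-1}b^2K^2)$. The $L^1_{t,x}$ norm of the last product is bounded by a constant times
\begin{align*}
&(\|G\|_{4/3}+\|A_0\|_2\|\phi\|_4)K+\|G\|_{L^{4/3}L^4}\|A\|_4\|\phi\|_{L^\infty L^2}+\|A_0\|_2\|A\|_4\|\phi\|_8^2\\
&\qquad\le C_K\mu^{-1}(\gamma+b).
\end{align*}
In the remaining part of $\tilde F_{02}$ we use $F_{02}=\kappa\partial_kT_{2k}$ and move the derivative off $T$:
\[
\|P_{\le\mu}(|\phi|^2F_{02})\|_1\les(\mu\|\phi\|_4+\|\nabla\phi\|_4)\|\phi\|_4K^2\le C_K\mu^{-1}\gamma .
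\]
We conclude that
\begin{equation}\label{A0}
|A_0'|\les\mu m+V_0(t),\qquad \|V_0\|_{L^1_t}\le C_K(b+\gamma).
\end{equation}

\textbf{Step 3: the conjugated equation.} Let $Y_\alpha=P_{\le\mu}a_\alpha-W_\alpha$. By \eqref{chij} and \eqref{chi0},
\[
Y_j=-\frac\kappa2P_{\le\mu}\im(\bar\phi\rho_j),\qquad
Y_0=-\frac\kappa2P_{\le\mu}\im\big(\bar\phi(\rho_0-A\cdot\psi)+\bar\phi(G-iA_0\phi)\big).
\]
Bernstein's inequality gives $\mu\|Y_j\|_2+\|\nabla Y_j\|_2\les bK$. The first part of $Y_0$ is $O(bK)$ in $L^2_{t,x}$. The second part is bounded in $L^1L^\infty$ by
\[
\mu^2\|\phi\|_4(\|G\|_{4/3}+\|A_0\|_2\|\phi\|_4)\le C_K\gamma .
\]
Since $\partial_\alpha\theta=A_{\alpha,\le\mu}-W_\alpha-Y_\alpha-A'_\alpha$, the identity \eqref{conj} holds with
\[
\cE w=-2(Y_j+A_j')\partial_jw-\big(\partial_j(Y_j+A'_j)+i(Y_0+A_0')-i|\nabla\theta|^2\big)w .
\]
Here $|\nabla\theta|^2\les|\tilde A_1|^2+|\tilde A_2|^2+\mu|A_1'|$. Collecting \eqref{At}, \eqref{A1} and \eqref{A0}, we obtain
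\[
|\cE w|\les m(|\nabla w|+\mu|w|)+\mu^{-1}V|\nabla w|+V'|w|,
\]
where the norms of $V$ and $V'$ in $L^1L^\infty+L^2_{t,x}$ are at most $C_Kb$ and $C_K(b+\gamma)$ respectively. We place the first term in the weighted part of $\cN$, using \eqref{gard}, and the other two in $L^1L^2+L^{4/3}$. This gives \eqref{Eb}.
\end{proof}

Multiplication by $e^{i\theta}$ preserves the $\cN$ norm, and it almost preserves frequency localization. If $\tilde P$ has a Schwartz kernel $\mathcal K$ and $\tilde Pf=f$, then
\begin{equation}\label{comm}
\|(1-\tilde P)(e^{i\theta}f)\|_p=\|[e^{i\theta},\tilde P]f\|_p\les\mu\,\big\||x|\mathcal K\big\|_{L^1}\|f\|_p,\qquad 1\le p\le\infty .
\end{equation}

\subsection{Dyadic and bilinear bounds}

\begin{proposition}\label{Pdy}
There is a sequence $(c_\lambda)$ with $\sum c_\lambda^2\le C_K$ such that
\begin{equation}\label{bil}
\|P_\lambda\psi\|_4\le c_\lambda,\qquad
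\sup_h\big\||P_\nu\psi|^h\,|P_\lambda\psi|\big\|_2\le C_K(\nu/\lambda)^{\frac12}c_\lambda\quad\text{for }\nu\le\lambda .
\end{equation}
Moreover $\|\psi\|_{L^\infty\dot H^s}\le C(M,K,s)\|\psi(t_0)\|_{\dot H^s}$ for every $s>0$.
\end{proposition}

\begin{proof}
By subdividing $I$ we may assume that $K$ is small, depending on $M$ and $s$. Then $\sigma_\mu\les1$ and $b+\gamma_\mu\les K$. Split $P_\lambda$ into boundedly many multipliers $P$, each with symbol supported in $\frac12\Omega$ for some $\lambda$-cell $\Omega$. Choose $\tilde P$ equal to $1$ on $\frac12\Omega$. Let $\mu=c\lambda$, $w=P\psi$ and
\[
d=\|w(t_0)\|_{L^2}+\|\cL_\mu w\|_{4/3}.
\]
By \eqref{mass} and \eqref{smooth},
\[
\|w\|_{L^\infty L^2}^2+\sup_h\lambda\|(m^h)^{\frac12}w\|_2^2\les d^2+d\|w\|_4 .
\]
We apply $\tilde Pe^{i\theta}$ to \eqref{conj} and use \eqref{duh}, \eqref{Wb}, \eqref{Eb} and \eqref{comm}. This gives
\[
\|w\|_4\les d+(d\|w\|_4)^{\frac12}+(c+c^{-1}K)\|w\|_S,
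\]
with a constant independent of $c$. We fix $c$ small and then take $K$ small. It follows that
\begin{equation}\label{wd}
\|w\|_S+\sup_h\lambda^{\frac12}\|(m^h)^{\frac12}w\|_2\les d .
\end{equation}

Let $d_\lambda$ be the sum of the quantities $d$ over the pieces of $P_\lambda$. The first bound in Lemma \ref{Lloc} ii) gives $\sum d_\lambda^2\les1+K^4\sum d_\lambda^2$. The second bound and Schur's test give
\[
\sum\lambda^{2s}d_\lambda^2\les_s\|\psi(t_0)\|_{\dot H^s}^2+K^4\sum\lambda^{2s}d_\lambda^2 .
\]
These sums are finite because $u$ is classical and $I$ is compact. So the last terms can be absorbed, and we take $c_\lambda=Cd_\lambda$.

For $\nu>\mu/2$ the bilinear bound follows from H\"older's inequality. For $\nu\le\mu/2$ we have $P_\nu\psi=P_\nu\psi_{\le\mu}$, and hence
\[
|P_\nu\psi(t,x)|^2\les\nu\,(k_\nu*R|\psi_{\le\mu}|^2)(t,x_1)\les\nu\,(k_\nu*m)(t,x_1).
\]
The right side is $O(\nu)$ times an average of translates of $m$, so \eqref{wd} applies.
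\end{proof}

\begin{corollary}\label{heavy}
For every $\eta>0$ there is a set $\Lambda$ of at most $C(M,K,\eta)$ dyadic numbers such that $\|\psi-\sum_{\lambda\in\Lambda}P_\lambda\psi\|_4\le\eta$.
\end{corollary}

\begin{proof}
Let $\Lambda=\{\lambda:\|P_\lambda\psi\|_4>\eta'\}$, which has at most $C_K\eta'^{-2}$ elements. By the Littlewood--Paley inequality and \eqref{bil},
\[
\Big\|\sum_{\lambda\notin\Lambda}P_\lambda\psi\Big\|_4^4
\les\sum_{\substack{\nu\le\lambda\\ \nu,\lambda\notin\Lambda}}\big\||P_\nu\psi||P_\lambda\psi|\big\|_2^2
\le C_K\sum_{\nu\le\lambda}\min(\eta'^2,\nu/\lambda)\,c_\lambda^2\le C_K\eta' .
\]
It remains to choose $\eta'$ small.
\end{proof}

\section{Interactions of dispersed waves}\label{sdisp}

In this section we identify the part of the nonlinearity which survives in the dispersed limit. We consider classical solutions $u_n$ on compact intervals $I_n$, with the same bounds $M$ and $K$, which satisfy \eqref{disp} with $\epsilon=\epsilon_n\to0$. We call this a \emph{dispersed sequence}, and we omit the index $n$ from $\psi$, $A$, $b$, etc.

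The class of dispersed sequences is preserved by rotations, by $n$-dependent rescalings and by passing to subsequences. To prove that a quantity tends to zero, it suffices to show that every subsequence has a further subsequence along which it is eventually as small as we wish. We use this without further comment. Let
\[
\psi_*=|\nabla|^{-1}\dv\psi .
\]
The section has two main results, in which $\mu$ and the symbols are independent of $n$.

\begin{proposition}\label{Plin}
We have $b\to0$. For every $\mu$ and every $p\in C_c^\infty(\R^2)$, we have $\|\cL_\mu p(D)\psi\|_{4/3}\to0$. In particular $\sigma_\mu\to0$.
\end{proposition}

\begin{proposition}\label{Pcub}
Let $p,q$ be smooth real symbols supported in a $1$-cell, with $q=1$ near the support of $p$. Let $\mu\le\frac18$ and $w=p(D)\psi_*$. Then
\[
\Big\|\cW w+\frac{i\kappa}2|q(D)\psi_*|^2w\Big\|_{4/3}\to0 .
\]
\end{proposition}

\subsection{Transversal interactions}
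We first express the geometric hypothesis in terms of $\psi$.

\begin{lemma}\label{L8}
For every $p\in C_c^\infty(\R^2)$ we have $\|p(D)\psi\|_8\to0$.
\end{lemma}

\begin{proof}
If $|I_n|\to0$ this follows from Bernstein's inequality. We may therefore assume that $\epsilon_n^{-1}|I_n|^{1/2}\to\infty$. By interpolation with $L^4$ it suffices to prove $\|p(D)\psi\|_\infty\to0$. This follows once we show that $\psi(t_n,x_n+\cdot)\rightharpoonup0$ in $L^2$ for any points $(t_n,x_n)$.

We take $x_n=0$ and work at time $t_n$. By \eqref{disp}, after applying isometries of $\cM$ we have $\dist(u_n,o)\to0$ in $L^1_{loc}$. Let $\zeta$ be a cutoff on $\cM$ which equals $1$ near $o$. Let $Z\in C_c^\infty(\cM;\mathbb C)$ be a holomorphic coordinate near the support of $\zeta$. Then $(1-\zeta(u_n))\psi\to0$ in $L^1_{loc}$, and $\nabla Z(u_n)\rightharpoonup0$ in $L^2$. Moreover
\[
\zeta(u_n)\psi_j=g_n\,\partial_jZ(u_n),
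\]
where $g_n$ is the complex coordinate, in the frame $e$, of the vector field $\zeta\,\partial/\partial\re Z$ along $u_n$. The functions $g_n$ are bounded, and $|\nabla g_n|\les|A|+|\psi|$. Since $|A|\les|x|^{-1}*|\psi|^2$, they are bounded in $W^{1,3/2}_{loc}$, and hence precompact in $L^2_{loc}$. Thus $\psi\to0$ in distributions, and therefore weakly in $L^2$.
\end{proof}

We use the following case of Tao's theorem \cite{Tao}. If $f,f'\in L^2(\R^2)$ have spectra in two fixed disjoint compact sets, then for every $p>\frac53$,
\begin{equation}\label{tao}
\|e^{it\Delta}f\cdot e^{it\Delta}f'\|_{L^p(\R^3)}\les\|f\|_{L^2}\|f'\|_{L^2}.
\end{equation}

\begin{lemma}\label{Ltr}
If $p,p'\in C_c^\infty(\R^2\setminus0)$ have disjoint supports, then
\[
\sup_h\big\||p(D)\psi|^h\,|p'(D)\psi|\big\|_2\to0 .
\]
\end{lemma}

\begin{proof}
By a partition of unity we may assume that $p,p'$ are supported in two discs whose doubles are disjoint, each double being contained in a cell. Let $w=p(D)\psi$. Let $\tilde P$ have a smooth symbol which equals $1$ on the first disc and is supported in its double.

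Fix $\eta\in(0,1)$. By \eqref{comm} we can fix $\mu$ so small that $z=\tilde Pe^{i\theta}w$ satisfies $\|z-e^{i\theta}w\|_4\le\eta$. By Lemma \ref{Lloc} i), Lemma \ref{Lsm}, \eqref{Wb} and Proposition \ref{Pphase}, the function $g=(\partial_t-i\Delta)(e^{i\theta}w)$ is bounded in $\cN(I_n)$, uniformly in $n$. The time exponents in $\cN$ are at most $2$. So we can split $I_n$ into $L$ intervals, on each of which $g$ has norm $O(L^{-1/2})$.

On each of these intervals, let $v$ be the free wave which agrees with $z$ at the left endpoint. By \eqref{duh}, $\|z-v\|_4\le CL^{-1/4}$, with $C$ independent of $n$ and $L$. We fix $L$ so that this is at most $\eta$. In the same way we approximate $w'=p'(D)\psi$ by a piecewise free wave $v'$, using its own cell and phase.

Let $f=|w|^h|w'|$. We have shown that
\[
f\le|v|^h|v'|+f_1,\qquad \|f_1\|_2\le C(p,p',K)\,\eta .
\]
Applying \eqref{tao} on the common refinement of the two partitions gives $\||v|^h|v'|\|_{7/4}\le C_\eta$, uniformly in $h$ and $n$. Hence
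\[
\|f\|_2^2\le\|f\|_2\|f_1\|_2+C_\eta\|f\|_{7/3}.
\]
Now $f$ is bounded in $L^2$, and $\|f\|_4\to0$ uniformly in $h$ by Lemma \ref{L8}. So the last term tends to zero. Since $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lemma}\label{Lpar}
For $q,q'\in C_c^\infty(\R^2\setminus0)$ and all $j,k$,
\begin{gather}
\sup_h\big\|\nabla\big((q(D)\psi_j)^h\,\overline{q'(D)\psi_k}\big)\big\|_2\to0,\label{slow}\\
\big\|q(D)(\psi+\nabla|\nabla|^{-1}\psi_*)\big\|_4\to0 .\label{grad}
\end{gather}
\end{lemma}

\begin{proof}
In \eqref{slow}, the part $P_{\le\nu}$ of the product contributes $O(\nu)$. To treat the part $P_{>\nu}$, split $q$ and $q'$ into pieces whose supports have diameter less than $\nu/10$. Only pairs with disjoint supports contribute, and they tend to zero by Lemma \ref{Ltr}. Then let $\nu\to0$.

The function in \eqref{grad} has components $q(D)\Delta^{-1}\partial_k(\partial_k\psi_j-\partial_j\psi_k)$. It is bounded in $L^2_{t,x}$, because $|\curl\psi|\les|A||\psi|$. It tends to zero in $L^8$ by Lemma \ref{L8}. Interpolation gives the claim.
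\end{proof}

To reduce matters to finitely many frequencies we use Corollary \ref{heavy}. We pass to a subsequence and group together the elements of $\Lambda$ whose ratios stay bounded. For any $\eta>0$ this gives
\begin{equation}\label{dec}
\Big\|\psi-\sum_{l=1}^L\Psi^l\Big\|_4\le\eta,\qquad \Psi^l=q_l(D/\lambda_n^l)\psi .
\end{equation}
Here $L$ and $q_l\in C_c^\infty(\R^2\setminus0)$ do not depend on $n$, and the ratio of any two distinct scales tends to $0$ or $\infty$. We may also arrange that each scale $\lambda^l_n$ is either identically $1$ or tends to $0$ or $\infty$. By \eqref{bil},
\begin{equation}\label{sep}
\sup_h\big\||\Psi^l|^h|\Psi^{l'}|\big\|_2\to0,\qquad l\ne l' .
\end{equation}

\subsection{Proof of Proposition \ref{Plin}}
We first show that $\|F_{12}\|_2\to0$. By \eqref{dec} and \eqref{sep}, it suffices to consider $\im(\Psi_1\bar\Psi_2)$ for a single $\Psi=\Psi^l$, which we rescale to frequency $1$. By \eqref{grad}, $\Psi=\nabla f+o(1)$ in $L^4$, where $f=-|\nabla|^{-1}q_l(D)\psi_*$. Finally,
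\[
2\im(\overline{\partial_1f}\,\partial_2f)=\curl\im(\bar f\nabla f),
\]
and this tends to zero in $L^2$ by \eqref{slow}. Thus $b\to0$.

By Lemma \ref{Lloc} i), it remains to prove that $\|\mathcal C\|_{4/3}\to0$. For $\nu\le\mu/2$ we write
\[
\mathcal C=[P,A_{0,\le\nu}]\psi+P(A_{0,>\nu}\psi)-(P_{\le\mu}A_{0,>\nu})P\psi .
\]
The commutator has norm $O_p(\nu K^3)$, so it suffices to treat the other two terms for fixed $\nu$. They are trilinear in $\psi$ and bounded from $L^4\times L^4\times L^4$ to $L^{4/3}$. By \eqref{dec} we may assume that $A_0$ is formed from $\Psi^l$ and $\Psi^{l'}$, and that the last factor is $\Psi^{l''}$. There are three cases.

Case 1: $l\ne l'$. Then $\|A_0\|_2\to0$ by \eqref{sep}.

Case 2: $l=l'\ne l''$. Only boundedly many dyadic frequencies of $A_0$ contribute. If $\lambda_n^{l''}$ is bounded, they lie between $\nu$ and a constant; otherwise they are comparable to $\lambda_n^{l''}$. So the singular integral in \eqref{coul} can be replaced by convolution with a kernel which is bounded in $L^1$. Both terms are then bounded by a constant times $\|\Psi^l\|_4\sup_h\||\Psi^l|^h|\Psi^{l''}|\|_2$, which tends to zero.

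Case 3: $l=l'=l''$. If $\lambda_n^l\to0$, then $A_{0,>\nu}=0$ for large $n$. Otherwise, only frequencies of $A_0$ larger than a fixed multiple of $\lambda_n^l$ contribute. That part of $A_0$ tends to zero in $L^2$, by \eqref{slow} applied to the rescaled sequence. \qed

\subsection{Proof of Proposition \ref{Pcub}}
Each coefficient of $\cW$ is a finite sum of terms $\mathcal K*(\overline{\mathcal S\psi}\,\mathcal S'\psi)$ and their conjugates. Here $\mathcal K$ is a Schwartz kernel, and $\mathcal S,\mathcal S'$ are Mikhlin multipliers. For any such $\mathcal S$ we claim that
\[
\sup_h\big\||\mathcal S(1-q(D))\psi|^h\,(|w|+|\nabla w|)\big\|_2\to0 .
\]
To see this, insert \eqref{dec}. The function $\mathcal S(1-q(D))\Psi^l$ is the convolution of $\Psi^l$ with a kernel which is bounded in $L^1$. If $\lambda_n^l$ tends to $0$ or $\infty$ we use \eqref{bil}. If $\lambda_n^l=1$ we use Lemma \ref{Ltr}, since $(1-q)q_l$ and $p$ have disjoint supports. This proves the claim.

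Consequently, up to an error which is $o(1)$ in $L^{4/3}$, we may replace $\psi$ by $q(D)\psi$ in the coefficients of $\cW w$. By \eqref{grad} we may then replace it by $\nabla f$, where $f=-|\nabla|^{-1}q(D)\psi_*$. Since $P_{\le\mu}q(D)=0$, the potentials \eqref{W} become
\[
W_j=-\frac\kappa2P_{\le\mu}\im(\bar f\partial_jf),\qquad W_0=-\frac\kappa2P_{\le\mu}\re(\bar f\Delta f).
\]

Now $\cW w+\frac{i\kappa}2|q(D)\psi_*|^2w$ is a trilinear multiplier applied to $(\psi_*,\bar\psi_*,\psi_*)$. Its symbol $\Sigma(\xi,\xi',\xi'')$ belongs to $C_c^\infty((\R^2\setminus0)^3)$, and the output frequency is $\xi-\xi'+\xi''$. On the diagonal $\xi=\xi'=\xi''$, the symbols of $W_j$, $\partial_jW_j$ and $W_0$ are
\[
-\frac\kappa2\frac{\xi_j}{|\xi|^2}q^2,\qquad 0,\qquad \frac\kappa2q^2 .
\]
Hence
\[
\Sigma(\xi,\xi,\xi)=\Big(-i\kappa+\frac{i\kappa}2+\frac{i\kappa}2\Big)q^2p=0 .
\]
By Taylor's formula,
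\[
\Sigma=\big((\xi-\xi')\cdot\Sigma_1+(\xi''-\xi')\cdot\Sigma_2\big)\tilde q(\xi)\tilde q(\xi')\tilde q(\xi''),
\]
with $\Sigma_1,\Sigma_2\in C_c^\infty$ and a real $\tilde q\in C_c^\infty(\R^2\setminus0)$. We expand $\Sigma_1$ and $\Sigma_2$ by Fourier inversion. The trilinear expression becomes an absolutely convergent average of terms
\[
\partial_j\big(y^{h_1}\,\overline{y^{h_2}}\big)\,y^{h_3},\qquad y=\tilde q(D)\psi_* .
\]
These tend to zero in $L^{4/3}$, uniformly in $h_1,h_2,h_3$, by \eqref{slow}. \qed

\section{Proof of Theorem \ref{main}}

In this section we combine the linear theory with the large data theory of the cubic NLS. We fix $E$ with $\kappa E<E_Q$ and take $M=1+\sqrt{2E}$.

The result we need is due to Dodson \cite{Do1,Do2}; the uniformity of the bound comes from the reduction in \cite{TVZ} on which those papers rely. \emph{There is $C_0(E)$ such that for every $v_0$ with $\|v_0\|_{L^2}^2\le2E$, the equation
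\begin{equation}\label{NLS}
(\partial_t-i\Delta)v=\frac{i\kappa}2|v|^2v
\end{equation}
has a global solution with data $v_0$, and $\|v\|_{L^4(\R^3)}\le C_0(E)$.} Indeed, $v/\sqrt2$ solves the standard cubic NLS and has mass at most $E$.

This bound is stable in the following sense. Suppose that $z\in L^4(I'\times\R^2)$ satisfies the Duhamel form of \eqref{NLS}, with data of mass at most $2E$ at the left endpoint $t'$, up to an additive error of $L^4$ norm at most $\epsilon_1$. If $\epsilon_1=\epsilon_1(E)$ is small, then
\begin{equation}\label{stab}
\|z\|_{L^4(I'\times\R^2)}\le C_0(E)+1 .
\end{equation}
To see this, let $v$ be the exact solution with the same data. On each interval $[t',t]$ the Strichartz estimate gives
\[
\|z-v\|_{L^4}\le\epsilon_1+C\big\||v|^2(z-v)\big\|_{L^{4/3}}+C\|z-v\|_{L^4}^3 .
\]
Then \eqref{stab} follows by a continuity argument and induction over the $O_E(1)$ subintervals on which $v$ is small in $L^4$.

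The following is the key step.

\begin{proposition}\label{Pkey}
Let $(u_n)$ be a dispersed sequence with $E(u_n)\le E$, and let $t_0=\min I_n$. For any dyadic numbers $\lambda=\lambda_n$,
\[
\|P_\lambda\psi\|_4\le C_1(E)\big\|\mathbf 1_{\{\lambda/4\le|\xi|\le4\lambda\}}(D)\psi(t_0)\big\|_{L^2}+o(1),
\]
where $C_1(E)$ is independent of $K$.
\end{proposition}

\begin{proof}
We rescale so that $\lambda=1$. By \eqref{grad}, it suffices to bound $p_0(D)\psi_*$ for a fixed smooth symbol $p_0$ supported in $\frac1{20}\Omega$, where $\Omega$ is a $1$-cell. Let $\ell=\delta/20$ and fix $\eta\in(0,1)$, which will be small depending on $K$.

\textbf{Step 1: choosing the cutoffs.} We look for a cutoff whose edge carries little $L^4$ norm. For $0\le l\le L$, let $\zeta_l$ be an even function such that
\[
\zeta_l(s)=1\ \text{ for }|s|\le\ell+\frac{l\,\ell}{L+1},\qquad
\zeta_l(s)=0\ \text{ for }|s|\ge\ell+\frac{(l+\frac12)\ell}{L+1}.
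\]
In between we use translates of a fixed smooth monotone profile, rescaled to that length. Let $p_l(\xi)=\zeta_l(\xi_1-|\xi_0|)\zeta_l(\xi_2)$.

The one dimensional multipliers $\zeta_l$ have bounded variation, so they are uniformly bounded on $L^4$. The differences $\zeta_{l+1}-\zeta_l$ have boundedly overlapping supports, and their kernels are uniformly bounded in $L^1$. Interpolating between $L^2$ and $L^\infty$, and using
\[
p_{l+1}-p_l=(\zeta_{l+1}-\zeta_l)\otimes\zeta_{l+1}+\zeta_l\otimes(\zeta_{l+1}-\zeta_l)
\]
in coordinates centered at $\xi_0$, we obtain
\[
\sum_{l<L}\|(p_{l+1}-p_l)(D)\psi_*\|_4^4\les K^4 .
\]
Take $L$ large. After passing to a subsequence, there is a fixed $l$ such that $p=p_l$ and $q=p_{l+1}$ satisfy
\begin{equation}\label{edge}
\|(q-p)(D)\psi_*\|_4\le\eta .
\end{equation}
Let $w=p(D)\psi_*$ and $d=\|w(t_0)\|_{L^2}$. Then $\|w\|_4\les K$ and $\|p_0(D)\psi_*\|_4\les\|w\|_4$. Both $w$ and $|w|^2w$ have spectrum in $\frac12\Omega$.

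\textbf{Step 2: choosing $\mu$.} By \eqref{gamma} and Proposition \ref{Pdy}, $\sum_\mu\gamma_\mu^2\le C_K$. After passing to a further subsequence, we can therefore fix $\mu\le\min(c_0,\frac18,\eta)$ such that $\gamma_\mu\le\eta$.

With $p$ and $\mu$ fixed, Proposition \ref{Plin} gives $b\to0$, $\sigma_\mu\to0$ and $\|\cL_\mu w\|_{4/3}\to0$. Hence \eqref{mass} and \eqref{smooth} imply
\begin{equation}\label{budget}
\|w\|_{L^\infty L^2}+\|m^{\frac12}w\|_2\les d+o(1).
\end{equation}
The implicit constant here depends only on $E$.

\textbf{Step 3: the approximate NLS.} Let $\tilde P$ have a fixed smooth symbol with values in $[0,1]$, equal to $1$ on $\frac12\Omega$ and supported in $\Omega$. Let $z=\tilde Pe^{i\theta}w$. Then
\[
\|z(t)\|_{L^2}^2\le\|\psi(t)\|_{L^2}^2\le2E\qquad\text{for all }t\in I_n .
\]
By \eqref{comm},
\[
\|z-e^{i\theta}w\|_4+\big\|\tilde P(e^{i\theta}|w|^2w)-|z|^2z\big\|_{4/3}\le C_K\eta .
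\]
By Proposition \ref{Pcub} and \eqref{edge},
\[
\Big\|\cW w+\frac{i\kappa}2|w|^2w\Big\|_{4/3}\le C_K\eta+o(1).
\]
We insert these bounds in \eqref{conj} and apply \eqref{duh} and \eqref{Eb}. On any interval $I'\subset I_n$, we find that $z$ satisfies the Duhamel form of \eqref{NLS} up to an error whose $L^4$ norm is at most
\begin{equation}\label{err}
C(E)\|m^{\frac12}w\|_{L^2(I'\times\R^2)}+C_K\eta+o(1).
\end{equation}
The $o(1)$ term does not depend on $I'$.

\textbf{Step 4: conclusion.} By \eqref{budget}, we can divide $I_n$ into $O_E(1)$ intervals on which the first term in \eqref{err} is at most $\epsilon_1/2$. If $\eta$ is small and $n$ is large, then \eqref{stab} applies on each of them. Thus $\|z\|_4\le C(E)$.

We now divide $I_n$ again into $O_E(1)$ intervals, this time so that $z$ is small in $L^4$ on each. There the cubic term can be absorbed in the Strichartz estimate. Using \eqref{budget} and \eqref{err}, we get
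\[
\|w\|_4\le\|z\|_4+C_K\eta\le C(E)\,d+C_K\eta+o(1).
\]
Since $\Omega\subset\{\frac14\le|\xi|\le4\}$ and $\eta$ is arbitrarily small, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The hypothesis \eqref{disp} is inherited by subintervals. Fix $K$, and suppose that no $\epsilon>0$ gives \eqref{L4} with $C(E)=K$. After shrinking the intervals, we obtain a dispersed sequence with $E(u_n)\le E$ and $\|\psi\|_4=K$.

By Corollary \ref{heavy} with $\eta=1$, there are sets $\Lambda_n$ of bounded cardinality such that
\[
K\le1+\Big\|\sum_{\lambda\in\Lambda_n}P_\lambda\psi\Big\|_4
\le1+C\Big(\sum_{\lambda\in\Lambda_n}\|P_\lambda\psi\|_4^2\Big)^{\frac12},
\]
where $C$ is absolute. We apply Proposition \ref{Pkey} to each of these finitely many frequencies. The annuli there have bounded overlap, so
\[
K\le1+C'C_1(E)M+o(1)
\]
with $C'$ absolute. This is a contradiction if $K=2+C'C_1(E)M$, which proves \eqref{L4}.

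By \eqref{L4} and Proposition \ref{Pdy}, every $H^s$ norm of $\psi$ stays bounded up to the right endpoint of $I$. By \eqref{coul}, $A$ and all its spatial derivatives are then bounded. Hence all covariant derivatives of $\nabla u$ are bounded in $L^2$, and $\partial_tu$ is bounded in $L^2\cap L^\infty$. If the endpoint is finite, it follows that $u-o$ stays bounded in every $H^k$, and $u$ can be continued. The left endpoint is treated by time reversal.
\end{proof}

\section{Applications: bubbles and global solutions}

In this section we prove the two corollaries. Both use the Poincar\'e inequality
\begin{equation}\label{poin}
\frac1{|B|^2}\int_B\int_B\dist(u(x),u(y))\,dx\,dy\le C\|\nabla u\|_{L^2(B)},
\end{equation}
which holds on every disc $B$.

\begin{proof}[Proof of Corollary \ref{bubble}]
Let $\epsilon=\epsilon(E(u))$. By Theorem \ref{main}, the condition \eqref{disp} fails on $[T-\frac1n,T)$ for every large $n$. So there are times $t_n$ in these intervals and discs $B(x_n,r_n)$, with $r_n\le\epsilon^{-1}n^{-1/2}$, on which the mean oscillation of $u(t_n)$ exceeds $\epsilon$.

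By \eqref{poin} we can choose isometries $g_n$ so that $v_n=g_nu(t_n,x_n+r_n\,\cdot)$ has $\dist(v_n,o)$ bounded in $L^1(B(0,1))$. The energies are bounded, so $\dist(v_n,o)$ is bounded in $H^1_{loc}$. By Rellich's theorem, used in normal coordinates at $o$ if $\cM=\mathbb H^2$, a subsequence converges almost everywhere. By uniform integrability the convergence holds in $L^1_{loc}$ for the distance of $\cM$. The limit has finite energy by lower semicontinuity, and its mean oscillation on the unit disc is at least $\epsilon$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{mono}]
The quantities $\mathsf N$ and $\mathsf P$ are conserved; they correspond to the rotations about $o$ and to the spatial translations. Let
\[
\mathsf n=\cosh\rho-1,\qquad v=\mathsf P/\mathsf N,\qquad \mathsf D=E(u)-|\mathsf P|^2/\mathsf N .
\]
Since $\sinh^2\rho=\mathsf n^2+2\mathsf n$, at each time we have
\begin{equation}\label{deficit}
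2\mathsf D=\int|\nabla\rho|^2+\mathsf n^2|\nabla\vartheta|^2+2\mathsf n|\nabla\vartheta-v|^2\,dx .
\end{equation}
Also $|v|^2\mathsf N\le E$ and $\rho^2\le2\mathsf n$. Ladyzhenskaya's inequality then gives $\|\rho\|_{L^4}^4\le C\mathsf N\mathsf D$.

Let $B$ be a disc of radius $\varrho$. If $\varrho|v|\ge1$, the mean oscillation of $u$ on $B$ is at most
\[
\frac2{|B|}\int_B\rho\le C\varrho^{-\frac12}(\mathsf N\mathsf D)^{\frac14}\le C(E\mathsf D)^{\frac14}.
\]
Suppose now that $\varrho|v|<1$. Where $\rho>1$, the energy density is bounded by a constant times the integrand in \eqref{deficit}. Where $\rho\le1$, the same is true after adding $C|v|^2\rho^2$. Therefore
\[
\int_B|\nabla u|^2\le C\mathsf D+C|v|^2\varrho\,\|\rho\|_{L^4}^2\le C\mathsf D+C(E\mathsf D)^{\frac12}.
\]
Together with \eqref{poin}, this shows that
\[
\osc_\infty(u(t))\le C\big(\mathsf D^{\frac12}+(E\mathsf D)^{\frac14}\big)
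\]
throughout the maximal interval of existence. If $\mathsf D$ is small, Theorem \ref{main} applies on that interval. Hence the interval is $\R$ and \eqref{L4} holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be} I. Bejenaru, \emph{A new resolution space for nonlinear Schr\"odinger equations and applications}, arXiv:2606.13927.

\bibitem{BIKT1} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Global Schr\"odinger maps in dimensions $d\ge2$: small data in the critical Sobolev spaces}, Ann. of Math. \textbf{173} (2011), 1443--1506.

\bibitem{BIKT2} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions}, Duke Math. J. \textbf{162} (2013), 1967--2025.

\bibitem{BIKT3} I. Bejenaru, A. D. Ionescu, C. E. Kenig and D. Tataru, \emph{Equivariant Schr\"odinger maps in two spatial dimensions: the $\mathbb H^2$ target}, Kyoto J. Math. \textbf{56} (2016), 283--323.

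\bibitem{CaHe} T. Candy and S. Herr, \emph{Transference of bilinear restriction estimates to quadratic variation norms and the Dirac--Klein--Gordon system}, Anal. PDE \textbf{11} (2018), 1171--1240.

\bibitem{CK} M. Christ and A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. \textbf{179} (2001), 409--425.

\bibitem{CH1} P.-H. Chung and D. Han, \emph{Large-data global criteria for two-dimensional critical-energy Schr\"odinger maps}, arXiv:2610.02721.

\bibitem{CH2} P.-H. Chung and D. Han, \emph{Nonscattering relative solitary waves below $4\pi$ for two-dimensional Schr\"odinger maps}, arXiv:2612.05966.

\bibitem{DW} W. Ding and Y. Wang, \emph{Local Schr\"odinger flow into K\"ahler manifolds}, Sci. China Ser. A \textbf{44} (2001), 1446--1464.

\bibitem{Do1} B. Dodson, \emph{Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$}, Duke Math. J. \textbf{165} (2016), 3435--3516.

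\bibitem{Do2} B. Dodson, \emph{Global well-posedness and scattering for the mass critical nonlinear Schr\"odinger equation with mass below the mass of the ground state}, Adv. Math. \textbf{285} (2015), 1589--1618.

\bibitem{Do3} B. Dodson, \emph{Global well-posedness for the Schr\"odinger map problem with small Besov norm}, arXiv:1701.08195.

\bibitem{DM} B. Dodson and J. L. Marzuola, \emph{Schr\"odinger maps to a K\"ahler manifold in two dimensions}, arXiv:2512.19559.

\bibitem{DS} B. Dodson and P. Smith, \emph{A controlling norm for energy-critical Schr\"odinger maps}, Trans. Amer. Math. Soc. \textbf{367} (2015), 7193--7220.

\bibitem{IT} M. Ifrim and D. Tataru, \emph{Global solutions for 1D cubic defocusing dispersive equations: Part I}, Forum Math. Pi \textbf{11} (2023), e31.

\bibitem{KSV} R. Killip, B. Stovall and M. Visan, \emph{Scattering for the cubic Klein--Gordon equation in two space dimensions}, Trans. Amer. Math. Soc. \textbf{364} (2012), 1571--1631.

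\bibitem{Li} Z. Li, \emph{Global Schr\"odinger map flows to K\"ahler manifolds with small data in critical Sobolev spaces: energy critical case}, J. Eur. Math. Soc. \textbf{25} (2023), 4879--4969.

\bibitem{McG} H. McGahagan, \emph{An approximation scheme for Schr\"odinger maps}, Comm. Partial Differential Equations \textbf{32} (2007), 375--400.

\bibitem{MRR} F. Merle, P. Rapha\"el and I. Rodnianski, \emph{Blowup dynamics for smooth data equivariant solutions to the critical Schr\"odinger map problem}, Invent. Math. \textbf{193} (2013), 249--365.

\bibitem{Pe} G. Perelman, \emph{Blow up dynamics for equivariant critical Schr\"odinger maps}, Comm. Math. Phys. \textbf{330} (2014), 69--105.

\bibitem{PV} F. Planchon and L. Vega, \emph{Bilinear virial identities and applications}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{42} (2009), 261--290.

\bibitem{Sm1} P. Smith, \emph{Conditional global regularity of Schr\"odinger maps: subthreshold dispersed energy}, Anal. PDE \textbf{6} (2013), 601--686.

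\bibitem{Sm2} P. Smith, \emph{Global regularity of critical Schr\"odinger maps: subthreshold dispersed energy}, arXiv:1112.0251.

\bibitem{ST1} J. Sterbenz and D. Tataru, \emph{Energy dispersed large data wave maps in $2+1$ dimensions}, Comm. Math. Phys. \textbf{298} (2010), 139--230.

\bibitem{ST2} J. Sterbenz and D. Tataru, \emph{Regularity of wave-maps in dimension $2+1$}, Comm. Math. Phys. \textbf{298} (2010), 231--264.

\bibitem{SSB} P.-L. Sulem, C. Sulem and C. Bardos, \emph{On the continuous limit for a system of classical spins}, Comm. Math. Phys. \textbf{107} (1986), 431--454.

\bibitem{Tao} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. \textbf{13} (2003), 1359--1384.

\bibitem{TVZ} T. Tao, M. Visan and X. Zhang, \emph{Minimal-mass blowup solutions of the mass-critical NLS}, Forum Math. \textbf{20} (2008), 881--919.

\bibitem{WZ} S. Wang and Y. Zhou, \emph{Periodic Schr\"odinger map flow on K\"ahler manifolds}, preprint, 2023.

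\bibitem{Wei} X. Wei, \emph{Non-scattering Schr\"odinger maps below the harmonic-map energy}, arXiv:2612.00980.

\end{thebibliography}

\end{document}
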